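\documentclass[12pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{{\R^{d}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Concave costs and tails of random matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to absolute constants, the cost of optimally matching random
points on the line and in the plane for every concave function of the distance.
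In particular, the best tail of an invariant matching of two planar Poisson
processes is $r^{-1}(\log r)^{-1/2}$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Optimal matching of random points is a basic problem of geometric probability,
and it also quantifies the convergence of empirical measures. The cost of a pair
is usually a power $r^p$ of its length $r$. In dimensions $d=1,2$ the problem
changes character at $p=d/2$. Below this exponent the cost comes from pairs of
neighbouring points, and at this exponent all scales contribute. The best known
instance is the theorem of Ajtai, Koml\'os and Tusn\'ady \cite{AKT}: the optimal
mean distance between two samples of $n$ uniform points in the unit square is of
order $\sqrt{\log n/n}$. Concave costs are of special interest because they
define metrics. Upper bounds for such costs are given in \cite{BL}, and concave
powers on the line are studied in \cite{CDES,GT}.

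Here we treat all concave costs at once. Let $d\in\{1,2\}$, $n\ge1$,
$L=n^{1/d}$, and let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent and uniform in
$\Lambda=[0,L)^d$, so that both samples have unit density. By a {\it cost} we
mean a continuous nondecreasing concave function
$\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$. We put
\begin{equation}\label{tau}
\tau(r)=\frac1{\sqrt{1+r}}\quad\text{if }d=1,\qquad\quad
\tau(r)=\frac1{(1+r)\sqrt{\log(e+r)}}\quad\text{if }d=2.
\end{equation}
Our main estimate reads
\begin{equation}\label{summary}
\E\min_{\sigma}\frac1n\sum_{i=1}^n\omega(|X_i-Y_{\sigma(i)}|)
\approx\int_0^L\omega'(r)\tau(r)\,dr,
\end{equation}
see Theorem~\ref{main}. The minimum is over permutations, and $\approx$ means that
the ratio of the two sides lies between positive absolute constants. No
regularity of $\omega$ beyond concavity is assumed. Moreover, one matching
attains the order \eqref{summary} for all costs simultaneously: the length of
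its typical pair exceeds $r$ with probability at most $C\tau(r)$. The same
results hold for the transport of one sample to the Lebesgue measure.

The estimates pass to infinite volume, where they close a logarithmic gap. Let
$D$ be the length of the typical pair in a translation invariant matching of two
independent Poisson processes of unit intensity. Holroyd, Pemantle, Peres and
Schramm \cite{HPPS} proved that for $d\le2$ one always has $\E D^{d/2}=\infty$,
and that $\p(D>r)\le Cr^{-d/2}$ can be achieved; see also \cite{HP} for
allocations. Huesmann and Sturm \cite[Theorem~1.3]{HS} considered the transport
between a Poisson process and the Lebesgue measure. For a concave $\omega$ and
$d\le 2$ their theorem says that the optimal mean cost is finite if
$\int_1^\infty\omega(r)r^{-1-d/2}dr<\infty$, and only if
$\liminf_{r\to\infty}\omega(r)r^{-d/2}=0$. In the plane these results leave
undecided, for instance, every cost growing like $r/(\log r)^\beta$ with
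$0<\beta\le1$. In Theorem~\ref{poisson} we construct a planar invariant matching
with
\begin{equation}\label{summary2}
\p(D>r)\le\frac{C}{r\sqrt{\log r}},\qquad r\ge2,
\end{equation}
and we show that the right-hand side cannot be replaced by a function of smaller
order. Consequently, a finite mean cost is possible in the plane if and only if
\begin{equation}\label{test}
\int_2^\infty\frac{\omega(r)}{r^2\sqrt{\log r}}\,dr<\infty,
\end{equation}
so the threshold in the above example is $\beta=1/2$. On the line the sufficient
condition of \cite{HS} turns out to be necessary.

We give two further results for the unit cube. Theorem~\ref{local} shows that
the optimal cost per point is comparable with $\omega(n^{-1/d})$ exactly when the
upper Matuszewska index of $\omega$ at zero is less than $d/2$.
Theorem~\ref{critical} concerns the cost $r^p$ on the unit interval. Goldman and
Trevisan \cite{GT} proved that the normalized optimal cost converges when
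$p\in(0,1)$ is different from $1/2$. We prove convergence for $p=1/2$, with the
normalization $\sqrt n\log n$ predicted by the conjecture in \cite{CDES}. We do
not identify the limit. We also note that, as in \cite{HPPS}, our planar matchings
use additional randomness.

The main new ingredient is the construction leading to \eqref{summary2}. The
classical hierarchical matching \cite{HPPS} corrects the imbalance of each dyadic
scale by jumps of that scale. In the plane each scale then carries a flux of
order one, which gives the tail $1/r$. On the other hand, the fluxes of different
scales add in squares \cite{AKT}, but the matchings which exploit this typically
move a point by a distance of order $\sqrt{\log n}$. We correct all the scales
between $2^k$ and $2^{2k}$ together, with a flux of order $\sqrt k$, and we divide
this flux equally among the $k/2$ dyadic jump lengths between $2^{k/2}$ and
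$2^k$. A length $r$ then carries a flux of order $1/\sqrt{\log r}$.

The remaining tools are familiar. The flows come from the method of random paths
\cite[Chapter~2]{LP}. For the lower bounds we smooth the gradient of the Newtonian
potential by the heat kernel and use singular integrals, in the spirit of
\cite{AST}. Subadditivity, which we need for $p=1/2$, is a standard device for
subcritical costs \cite{BB}.

The paper is arranged as follows. In Section~\ref{sec:trunc} we represent concave
costs by the truncated distances $r\wedge R$ and bound the latter from below. In
Section~\ref{sec:flows} we construct the matching with tail $\tau$. In
Section~\ref{sec:costs} we give examples, combine the two bounds into
\eqref{summary}, and derive the results on Poisson processes, on scaling and on
the critical exponent.

\section{Truncated costs}\label{sec:trunc}

Below $c$ and $C$ are positive absolute constants, which may change from line to
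line. We write $|A|$ for the Lebesgue measure of $A$, $B(z,R)$ for the open ball,
and $\omega'$ for the right derivative of $\omega$. Let
$$
\mu=\sum_{i=1}^n\delta_{X_i}.
$$
Throughout, $\nu$ is either $\sum_{i=1}^n\delta_{Y_i}$ (the {\it bipartite} case)
or the Lebesgue measure on $\Lambda$ (the {\it semi-discrete} case). Unless stated
otherwise, the results apply to both. A {\it plan} between two measures of equal
mass is a measure on $\Rd\times\Rd$ having them as marginals. We define
$$
W(\omega)=\min\Big\{\int\omega(|x-y|)\,\pi(dx,dy):\ \pi\text{ is a plan between }
\mu\text{ and }\nu\Big\}.
$$
By the Birkhoff--von Neumann theorem, in the bipartite case $\E W(\omega)/n$ is
the left-hand side of \eqref{summary}. The {\it typical distance} of a random plan
$\pi$ of mass $n$ is a random variable $D$ with
$$
\p(D\in A)=\frac1n\,\E\,\pi\{(x,y):|x-y|\in A\}.
$$

The function $\tau$ of \eqref{tau} is decreasing, $\tau(r/2)\le C\tau(r)$, and
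$|\tau'(r)|\approx\tau(r)/(1+r)$. Let
$$
H(R)=\int_0^R\tau(r)\,dr .
$$
Clearly $H(R)\le R$, and for $R\ge4$ we have
\begin{equation}\label{H}
H(R)\approx\sqrt R\quad\text{if }d=1,\qquad\quad
H(R)\approx\sqrt{\log R}\quad\text{if }d=2.
\end{equation}
We denote by $\omega_R(r)=r\wedge R$ the {\it truncated cost}.

\begin{lemma}\label{mixture}
For every cost $\omega$ and $L>0$ there is a measure $\varrho$ on $(0,L]$ such that
$$
\omega(r\wedge L)=\int\omega_R(r)\,\varrho(dR),\quad r\ge0,\qquad\text{and}\qquad
\int H(R)\,\varrho(dR)=\int_0^L\omega'(r)\tau(r)\,dr.
$$
\end{lemma}
\begin{proof}
Since $\omega'$ is nonnegative, nonincreasing and right-continuous, we may define
$\varrho$ by $\varrho((r,L])=\omega'(r)$, $0<r<L$. Both identities follow from
Tonelli's theorem.
\end{proof}

We shall test $\mu-\nu$ against the following kernels. Let $R\ge4$. For $d=1$ we
let $G(x)=\operatorname{sgn}(x)\ind_{\{|x|<R\}}$. For $d=2$ we consider
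$g_t(x)=(4\pi t)^{-1}e^{-|x|^2/(4t)}$ and let
\begin{equation}\label{G}
G(x)=\int_1^{R^2}\partial_1g_t(x)\,dt
=-\frac{x_1}{2\pi|x|^2}\Big(e^{-|x|^2/(4R^2)}-e^{-|x|^2/4}\Big).
\end{equation}

\begin{lemma}\label{kernel}
$G$ is odd, $|G|\le1$, $\|G\|_1\le2R$ and $\int_{B(0,R)}G^2\ge cH(R)^2$.
\end{lemma}
\begin{proof}
This is evident for $d=1$. Let $d=2$. The difference of the exponentials in
\eqref{G} lies between $0$ and $1\wedge(|x|^2/4)$, hence $|G|\le1$. For
$2\le|x|\le R$ the difference is at least $e^{-1/4}-e^{-1}$, so the integral of
$G^2$ over this annulus is at least $c\log(R/2)$. Finally,
$\|\partial_1g_t\|_1=(\pi t)^{-1/2}$, which gives $\|G\|_1\le2R$.
\end{proof}

We recall the Calder\'on--Zygmund theorem \cite[Chapter~II, Section~2]{Stein}. If
$T$ is a Schwartz function on $\R^2$ such that $|\hat T|\le A$ and
$|\nabla T(x)|\le A|x|^{-3}$, then
\begin{equation}\label{CZ}
\lambda\,\big|\{|T*f|>\lambda\}\big|\le CA\|f\|_1,\qquad\lambda>0,\quad f\in L^1(\R^2).
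\end{equation}
By mollification and Fatou's lemma, \eqref{CZ} extends to finite signed measures
$f$, with the total variation in place of $\|f\|_1$.

\begin{lemma}\label{weak}
For $R\ge4$ and $\lambda>0$ we have
$\lambda\,\big|\{|G*(\mu-\nu)|>\lambda\}\big|\le CW(\omega_R)$.
\end{lemma}
\begin{proof}
For every plan $\pi$ between $\mu$ and $\nu$,
\begin{equation}\label{Gpi}
G*(\mu-\nu)(z)=\int\big[G(z-x)-G(z-y)\big]\pi(dx,dy).
\end{equation}
If $d=1$, then the integrand has norm at most $4\omega_R(|x-y|)$ in $L^1(dz)$, and
we conclude by Markov's inequality.

Let $d=2$. By Lemma~\ref{kernel}, the pairs with $|x-y|>R$ contribute to
\eqref{Gpi} a function of $L^1$ norm at most $4R\,\pi\{|x-y|>R\}$. For the other
pairs we write
$$
G(z-x)-G(z-y)=\int_0^1(y-x)\cdot\nabla G\big(z-x-s(y-x)\big)\,ds.
$$
Their contribution is therefore $\partial_1G*f_1+\partial_2G*f_2$, where $f_1,f_2$
are signed measures of total variation at most $\int_{|x-y|\le R}|x-y|\,d\pi$. For
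$T=\partial_jG$ we have, uniformly in $R$,
$$
|\hat T(\xi)|\le\int_0^\infty|\xi|^2e^{-t|\xi|^2}dt\le1,\qquad
|\nabla T(x)|\le C\int_0^\infty t^{-5/2}e^{-|x|^2/(8t)}dt\le\frac C{|x|^3}.
$$
We apply Markov's inequality to the first contribution and \eqref{CZ} to the other
two, each at the level $\lambda/3$. Then we minimize over $\pi$.
\end{proof}

\begin{proposition}\label{lower}
For $0<R\le L$ we have $\E W(\omega_R)\ge c\,nH(R)$.
\end{proposition}
\begin{proof}
Let $A$ be the union of the balls $B(X_i,1/4)$. In any plan, the pairs with
$|x-y|<1/4$ have mass at most $\nu(A)$, and $\E\nu(A)\le n|B(0,1/4)|\le n/2$. Thus
\begin{equation}\label{nearest}
\E W(\omega_R)\ge(R\wedge\tfrac14)\,n/2,
\end{equation}
which settles the case $R\le16$. If $16<R\le L$, then $H(R/4)\approx H(R)$, and
$W(\omega_R)\ge W(\omega_{R/4})$. It is therefore enough to consider
$4\le R\le L/4$.

Fix $z$ with $B(z,R)\subset\Lambda$, and let $V(z)=G*(\mu-\nu)(z)$. This is a sum
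of $n$ independent identically distributed centered variables bounded by $2$,
namely $G(z-X_i)-G(z-Y_i)$ in the bipartite case, and $G(z-X_i)-\E G(z-X_i)$ in the
semi-discrete case. Since $G$ is odd, the variance $v$ of $V(z)$ satisfies
$$
v\ge n\Var G(z-X_1)=\min_{a\in\R}\int_\Lambda\big(G(z-x)-a\big)^2dx
\ge\int_{B(0,R)}G^2\ge cH(R)^2 .
$$
In particular $v\ge c$, so $\E V(z)^4\le3v^2+4v\le Cv^2$. By the Paley--Zygmund
inequality, $\p(|V(z)|>\sqrt v/2)\ge c$. The admissible points $z$ form a set of
measure $(L-2R)^d\ge n/4$. Hence, if $\lambda$ is a small absolute multiple of
$H(R)$, then $\E|\{|V|>\lambda\}|\ge cn$. The result follows from
Lemma~\ref{weak}.
\end{proof}

\section{Flows}\label{sec:flows}

Let $K=\lfloor\log_2L\rfloor$ and $\ell_k=2^{k-K}L$, so that
\begin{equation}\label{ell}
2^k\le\ell_k<2^{k+1},\qquad k=0,\dots,K.
\end{equation}
The dyadic subcubes of $\Lambda$ of side $\ell_k$ are said to be of {\it level} $k$.
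Let $\mu_k$ be the measure with constant density $\mu(Q)/|Q|$ on each cube $Q$ of
level $k$. Then $\mu_K$ is the Lebesgue measure on $\Lambda$.

We shall pass from $\mu$ to $\mu_K$ in stages, using the gluing lemma
\cite[Chapter~1]{Villani}. Given random plans between consecutive terms of a finite
sequence of measures, we regard them, for a fixed sample, as the transitions of a
Markov chain. This gives a random plan between the first and the last measure. It
also realizes all the typical distances on one probability space, in such a way
that the typical distance of the glued plan is at most the sum of those of the
stages.

We first consider a square divided into $2^p\times2^p$ congruent {\it cells}. Two
cells with a common side are joined by an {\it edge}, oriented rightwards or
upwards. A {\it flow} is a real function $\theta$ on the edges, and
$\dv\theta(Q)$ is its net outflow from the cell $Q$.

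\begin{lemma}\label{unitflow}
Let $p\ge1$. There are flows $\theta^Q$, indexed by the cells, such that
$\dv\theta^Q(Q')=\ind_{\{Q'=Q\}}-4^{-p}$ and, for every edge $e$,
$$
|\theta^Q_e|\le4,\qquad\sum_Q\theta^Q_e=0,\qquad\sum_Q(\theta^Q_e)^2\le16p.
$$
\end{lemma}
\begin{proof}
Let $S_j(Q)$ be the dyadic square of $2^j\times2^j$ cells which contains $Q$. Choose
independent cells $Q_j$, uniform in $S_j(Q)$, for $j=0,\dots,p$. Join $Q_{j-1}$ to
$Q_j$ by going first along the row of $Q_{j-1}$ and then along the column of $Q_j$.
This path stays in $S_j(Q)$. It crosses a given edge at most once, and it does so
with probability at most $2^{1-j}$.

Let $\vartheta^Q_e$ be the expected net number of crossings of $e$ by the
concatenation of the $p$ paths. Since $Q_0=Q$ and $Q_p$ is uniform, $\vartheta^Q$
has the required divergence. Let $j(Q,e)\ge1$ be the least $j$ such that $S_j(Q)$
contains both ends of $e$. Then
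$$
|\vartheta^Q_e|\le\sum_{j\ge j(Q,e)}2^{1-j}=2^{2-j(Q,e)}\le2 .
$$
At most $4^j$ cells $Q$ have $j(Q,e)=j$, hence $\sum_Q(\vartheta^Q_e)^2\le16p$. We
now let $\theta^Q=\vartheta^Q-4^{-p}\sum_{Q'}\vartheta^{Q'}$. The subtracted flow has
zero divergence, and centering does not increase the sum of squares.
\end{proof}

The next lemma is the key step. It equalizes up to $k$ dyadic scales at once, and,
outside a rare event, it uses only jumps no longer than the smallest of these scales.

\begin{lemma}\label{stage}
Let $d=2$, let $k\ge2$ be even, and let $k<k'\le(2k)\wedge K$. There is a random plan
between $\mu_k$ and $\mu_{k'}$ whose typical distance $D_k$ satisfies
$$
D_k\le2^{2k+2}\qquad\text{and}\qquad\p(D_k>r)\le C\tau(r\vee2^{k/2}),\quad r\ge0.
$$
\end{lemma}
\begin{proof}
The measures $\mu_k$ and $\mu_{k'}$ give the same mass to each square $S$ of level
$k'$. We construct the plan in each such square separately, so that
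$D_k\le\sqrt2\,\ell_{k'}\le2^{2k+2}$. Let $m=k/2$ and $\ell=\ell_k$. We divide $S$ into
the cells of level $k$, apply Lemma~\ref{unitflow} with $p=k'-k\le k$, and define
$$
F_e=\sum_{Q\subset S}\mu(Q)\,\theta^Q_e .
$$
Then
\begin{equation}\label{divF}
\dv F(Q)=\mu(Q)-4^{-p}\mu(S)=\mu_k(Q)-\mu_{k'}(Q).
\end{equation}
Each point $X_i$ falls in a given cell with probability $\ell^2/n$. Therefore $F_e$ is
a sum of $n$ independent centered variables bounded by $4$, and
\begin{equation}\label{varF}
\E F_e^2=\ell^2\sum_{Q\subset S}(\theta^Q_e)^2\le16k\ell^2 .
\end{equation}

We call $S$ {\it good} if $\mu(Q)\ge\ell^2/2$ for all its cells and
$|F_e|\le2^{m-3}\ell$ for all its edges, and {\it bad} otherwise. By Chernoff's bound,
$\p(\mu(Q)<\ell^2/2)\le e^{-\ell^2/8}$. By Bernstein's inequality, \eqref{varF} and
$2^m\le\ell$,
$$
\p(|F_e|>2^{m-3}\ell)\le2\exp\Big(-\frac{2^{k-6}\ell^2}{32k\ell^2+2^m\ell/3}\Big)
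\le2\exp(-c\,2^k/k).
$$
There are at most $3\cdot4^k$ cells and edges in $S$, so
$\p(S\text{ is bad})\le C2^{-6k}$. Since $\E\mu(S)^2\le2|S|^2$, the Cauchy--Schwarz
inequality gives
\begin{equation}\label{bad}
\E\sum_{S\text{ bad}}\mu(S)\le Cn2^{-3k}.
\end{equation}
In the bad squares we use the normalized product of the restrictions of $\mu_k$ and
$\mu_{k'}$.

Let $S$ be good. For an edge $e$ with $F_e\ne0$, let $Q_e$ be the cell which the flow
leaves through $e$, and let $Q_e'=Q_e+\ell u_e$, where $|u_e|=1$, be the cell which it
enters. For $m<j\le k$ we define a measure $\gamma_{e,j}$ on $S\times S$ by
$$
\int f\,d\gamma_{e,j}=\sum_{s=0}^{2^{k-j}-1}\int_{Q_e+s\ell_ju_e}f(x,x+\ell_ju_e)\,dx .
$$
It is carried by pairs at distance $\ell_j$ and has total mass $\ell^3/\ell_j$. Its first
marginal lives on $Q_e\cup Q_e'$ and has density at most $\ell/\ell_j$. The difference of
its first and second marginals telescopes, and has density $\ind_{Q_e}-\ind_{Q_e'}$. Let
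$$
\gamma=\sum_e\frac{|F_e|}{m\ell^2}\sum_{j=m+1}^{k}\gamma_{e,j},
$$
and let $\gamma^{(1)},\gamma^{(2)}$ be the marginals of $\gamma$. The inner sum has $m$
terms, so by \eqref{divF},
\begin{equation}\label{marg}
\gamma^{(1)}-\gamma^{(2)}=\mu_k-\mu_{k'}\qquad\text{on }S.
\end{equation}
Each cell is incident to at most four edges. Hence the density of $\gamma^{(1)}$ is at most
$$
4\cdot\frac{2^{m-3}\ell}{m\ell^2}\sum_{j>m}\frac{\ell}{2^j}=\frac1{2m}\le\frac12,
$$
and so $\gamma^{(1)}\le\mu_k$ on $S$. We add to $\gamma$ the image of the measure
$\mu_k-\gamma^{(1)}$ on $S$ under $x\mapsto(x,x)$. By \eqref{marg}, the sum is a plan
between the restrictions of $\mu_k$ and $\mu_{k'}$ to $S$. This completes the construction.

All the squares $S$ together contain at most $2n/\ell^2$ edges, and
$\E|F_e|\le4\ell\sqrt k$ by \eqref{varF}. Thus the expected mass moved by the distance
$\ell_j$ in the good squares is at most
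$$
\frac{2n}{\ell^2}\cdot\frac{4\ell\sqrt k}{m\ell^2}\cdot\frac{\ell^3}{\ell_j}
=\frac{16n}{\ell_j\sqrt k}.
$$
We sum this over $j>m$ with $\ell_j>r$ and use \eqref{bad}. With $\rho=r\vee2^m$ we obtain
$$
\p(D_k>r)\le\frac{C}{\rho\sqrt k}+C2^{-3k}.
$$
We may assume that $r\le2^{2k+2}$, for otherwise the probability is zero. Then
$\tau(\rho)\ge c/(\rho\sqrt k)\ge c2^{-3k}$, and the proof is complete.
\end{proof}

\begin{proposition}\label{upper}
There is a random plan between $\mu$ and the Lebesgue measure on $\Lambda$ whose typical
distance satisfies $\p(D>r)\le C\tau(r)$ for all $r\ge0$.
\end{proposition}
\begin{proof}
Let $d=2$. We first pass from $\mu$ to $\mu_{2\wedge K}$ by spreading each point over its
square, which moves mass by less than $12$. Then for $k=2,4,8,\dots$, $k<K$, we pass from
$\mu_k$ to $\mu_{(2k)\wedge K}$ by Lemma~\ref{stage}. We put $D_k=0$ for $k\ge K$. After
gluing,
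$$
D\le12+D_2+D_4+D_8+\cdots.
$$
It suffices to consider $r\ge400$. Let $b$ be the largest power of two with
$2^{b/2}\le r$, so that $r<2^b$. We split the stages into three groups. The stages with
$k\le b/8$, together with the initial one, contribute at most
$$
12+2\cdot2^{b/4+2}\le12+8\sqrt r\le r/2 .
$$
Each of the three stages $k=b/4,\,b/2,\,b$ contributes more than $r/6$ with probability at
most $C\tau(r/6)\le C\tau(r)$. Finally, the probability that $D_k>0$ for some $k\ge2b$ is at
most
$$
C\big(\tau(2^b)+\tau(2^{2b})+\tau(2^{4b})+\cdots\big)\le C\tau(2^b)\le C\tau(r).
$$
This proves the planar case.

For $d=1$ the usual dyadic construction suffices. We pass from $\mu$ to $\mu_0$, moving mass
by less than $2$. To pass from $\mu_k$ to $\mu_{k+1}$, in each interval of level $k+1$ with
halves $Q,Q'$ we move the mass $|\mu(Q)-\mu(Q')|/2$ from the heavier half to the lighter one,
and leave the rest in place. The typical distance $D_k$ of this stage is at most $2^{k+2}$.
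Since $\E(\mu(Q)-\mu(Q'))^2=2\ell_k$, we have $\p(D_k>0)\le2^{-k/2}$. Let $r\ge4$. The initial
stage and those with $2^{k+2}\le r/4$ contribute at most $r$ in total. Hence
$\p(D>r)\le\sum_{2^k>r/16}2^{-k/2}\le Cr^{-1/2}$.
\end{proof}

\begin{corollary}\label{matching}
There is a random permutation $\sigma$ such that
$$
\frac1n\sum_{i=1}^n\p\big(|X_i-Y_{\sigma(i)}|>r\big)\le C\tau(r),\qquad r\ge0.
$$
\end{corollary}
\begin{proof}
We apply Proposition~\ref{upper} to both samples and glue the two plans along the Lebesgue
measure. The resulting plan has $\p(D>r)\le2C\tau(r/2)$, and it is given by a doubly
stochastic matrix $(a_{ij})$. By the Birkhoff--von Neumann theorem we can draw $\sigma$ so
that, given the samples, $\sigma(i)=j$ with probability $a_{ij}$. This does not change the law
of the typical distance.
\end{proof}

\section{Concave costs}\label{sec:costs}

It is often convenient to rescale $\Lambda$ to the unit cube. For a cost $\omega$ we let
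$$
E_n(\omega)=\frac1n\,\E W\big(\omega(\cdot/L)\big).
$$
This is the expected optimal cost per point for uniform samples in $[0,1)^d$. With
$\delta=n^{-1/d}$, the integral in \eqref{summary} becomes
\begin{equation}\label{J}
J(\delta)=\int_0^1\omega'(r)\tau(r/\delta)\,dr
=\omega(1)\tau(1/\delta)+\int_0^{1/\delta}\omega(\delta t)|\tau'(t)|\,dt .
\end{equation}
We use \eqref{J} as the definition of $J(\delta)$ for all $0<\delta\le1$.

\subsection{Examples}

We compute the order of $J(n^{-1/d})$ for large $n$. By Theorem~\ref{main} below, this is the
order of $E_n(\omega)$. In this subsection the constants may depend on $\omega$. When a formula
is given only near zero, we continue $\omega$ by a tangent line.

\begin{enumerate}
\item Let $\omega(r)=r^p$, $0<p\le1$. For $p<d/2$ we get $n^{-p/d}$. For $d=1$ we get
$n^{-1/2}\log n$ if $p=1/2$, and $n^{-1/2}$ if $p>1/2$. For $d=2$ and $p=1$ we recover the rate
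$\sqrt{\log n/n}$ of \cite{AKT}.

\item Let $d=2$ and $\omega(r)=r\exp(\log^\gamma(1/r))$ near zero, where $0<\gamma<1$. Put
$u=\log(1/\delta)$. For $0\le s\le u$, the difference $u^\gamma-(u-s)^\gamma$ lies between
$\gamma su^{\gamma-1}$ and $su^{\gamma-1}$. Therefore
$$
J(\delta)\approx\delta\int_0^u\frac{e^{(u-s)^\gamma}}{\sqrt{1+s}}\,ds
\approx\omega(\delta)\,u^{(1-\gamma)/2}.
$$
Thus the cost exceeds $\omega(n^{-1/2})$ by the factor $(\log n)^{(1-\gamma)/2}$. Jensen's
inequality combined with \cite{AKT} only bounds this factor by $(\log n)^{1/2}$, and the
hierarchical matching by $(\log n)^{1-\gamma}$. Neither bound is sharp for any $\gamma\in(0,1)$.

\item Let $d=1$ and $\omega(r)=\sqrt r\log^\beta(1/r)$ near zero. Then $\sqrt n\,J(1/n)$ is of
order $(\log n)^{1+\beta}$ if $\beta>-1$, of order $\log\log n$ if $\beta=-1$, and of order $1$
if $\beta<-1$.
\end{enumerate}

\subsection{Estimates}

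We can now prove our main result.

\begin{theorem}\label{main}
Let $d\in\{1,2\}$. For all $n\ge1$ and all costs $\omega$,
$$
c\int_0^L\omega'(r)\tau(r)\,dr\le\frac1n\,\E W(\omega)\le C\int_0^L\omega'(r)\tau(r)\,dr,
$$
with absolute constants. Equivalently, $E_n(\omega)\approx J(n^{-1/d})$. The upper bound is
achieved by the plan of Proposition~\ref{upper} in the semi-discrete case, and by the matching
of Corollary~\ref{matching} in the bipartite case, neither of which depends on $\omega$.
\end{theorem}
\begin{proof}
Let $\varrho$ be the measure of Lemma~\ref{mixture}. For every plan $\pi$ between $\mu$ and $\nu$,
$$
\int\omega(|x-y|)\,d\pi\ge\iint\omega_R(|x-y|)\,d\pi\,\varrho(dR)
\ge\int W(\omega_R)\,\varrho(dR).
$$
By Proposition~\ref{lower} and Lemma~\ref{mixture},
$$
\E W(\omega)\ge cn\int H(R)\,\varrho(dR)=cn\int_0^L\omega'(r)\tau(r)\,dr .
$$
On the other hand, let $D$ be the typical distance in Proposition~\ref{upper} or
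Corollary~\ref{matching}. Since $D\le2L$ and $\omega'\tau$ is nonincreasing,
$$
\frac1n\,\E W(\omega)\le\E\omega(D)=\int_0^{2L}\omega'(r)\p(D>r)\,dr
\le2C\int_0^L\omega'(r)\tau(r)\,dr.\qedhere
$$
\end{proof}

\begin{remark}
For $d\ge3$ the answer is simply $\E W(\omega)\approx n\omega(1)$, with constants depending on
$d$. Indeed, the optimal mean distance per point is then bounded \cite{Tal}, so the upper bound
follows from Jensen's inequality. The lower bound follows from the argument leading to
\eqref{nearest}.
\end{remark}

We turn to infinite volume. An {\it invariant plan} is a random measure $q$ on $\Rd\times\Rd$ with
the following properties. Its law is invariant under the shifts $(x,y)\mapsto(x+a,y+a)$. Its first
marginal is a Poisson process of unit intensity. Its second marginal is an independent Poisson
process of unit intensity in the bipartite case, and the Lebesgue measure in the semi-discrete
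case. An integer-valued bipartite invariant plan is an {\it invariant matching}. By invariance,
\begin{equation}\label{palm}
\E\,q\{(x,y):x\in A,\ |x-y|\in A'\}=|A|\,\p(D\in A')
\end{equation}
for a finite random variable $D$, which we again call the typical distance.

\begin{theorem}\label{poisson}
Let $d\in\{1,2\}$. There are an invariant matching and a semi-discrete invariant plan such that
\begin{equation}\label{tailup}
\p(D>r)\le C\tau(r),\qquad r\ge0.
\end{equation}
Every invariant plan satisfies
\begin{equation}\label{taillow}
\int_0^R\p(D>r)\,dr\ge c\int_0^R\tau(r)\,dr,\qquad R>0,
\end{equation}
and consequently $\limsup_{r\to\infty}\p(D>r)/\tau(r)\ge c$.
\end{theorem}
\begin{proof}
Let $\pi_n$ be the plan of Proposition~\ref{upper}, or the plan
$\sum_i\delta_{(X_i,Y_{\sigma(i)})}$ of Corollary~\ref{matching}. Let $U$ be independent and
uniform in $\Lambda$, and let $q_n$ be the image of $\pi_n$ under $(x,y)\mapsto(x-U,y-U)$. We have
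$\p(x-U\in A)\le|A|/n$ for every $x$. Hence $\E q_n\{x\in A\}\le|A|$ and
\begin{equation}\label{tight}
\E q_n\{x\in A,\ |x-y|>r\}+\E q_n\{y\in A,\ |x-y|>r\}\le C|A|\tau(r).
\end{equation}
The first bound shows that the laws of $q_n$ are tight in the vague topology. Let $q$ be a limit in
law along a subsequence. By Fatou's lemma, \eqref{tight} also holds for $q$ when $A$ is open.

For $f\in C_c(\Rd)$, the integrals of $f(x)$ and $f(y)$ against $q_n$ and $q$ can be restricted by a
continuous cutoff to $|x-y|\le2r$. By \eqref{tight}, the mean error tends to zero as $r\to\infty$,
uniformly in $n$. So the marginals of $q_n$ converge jointly in law to those of $q$. They also
converge to two independent Poisson processes, or to a Poisson process and the Lebesgue measure, by
the Poisson approximation of the binomial process. For fixed $a$, the total variation distance
between the laws of $U$ and $U+a$ tends to zero, hence $q$ is invariant. In the bipartite case $q$ is
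integer-valued, because the $q_n$ are. Now \eqref{tailup} follows from \eqref{palm} and \eqref{tight}.

Next, let $q$ be any invariant plan and let $R>0$. We take $n$ so large that $L\ge R$. After enlarging
the probability space, we may list the points of the first marginal in $\Lambda$ as $X_1,\dots,X_N$.
Here $X_1,X_2,\dots$ are independent and uniform in $\Lambda$, and $N$ is an independent Poisson
variable with mean $n$. In the bipartite case we likewise list the points of the second marginal as
$Y_1,\dots,Y_{N'}$. In the semi-discrete case we put $N'=n$.

We restrict $q$ to $\Lambda\times\Lambda$ and delete the pairs involving points with index greater
than $n$. The remaining measure has marginals dominated by $\mu$ and $\nu$. It can be completed to a
plan between $\mu$ and $\nu$ by adding a mass of at most
$$
\Delta=n-q(\Lambda\times\Lambda)+(N-n)_++(N'-n)_+ .
$$
By \eqref{palm}, $\E q(\Lambda\times\Lambda)\ge(L-2\rho)^d\,\p(D\le\rho)$ for $0<\rho<L/2$. Also,
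$\E|N-n|\le\sqrt n$, and the same holds for $N'$. Thus $\E\Delta=o(n)$. By Proposition~\ref{lower} and
\eqref{palm},
$$
cnH(R)\le\E W(\omega_R)\le n\,\E(D\wedge R)+R\,\E\Delta .
$$
We divide by $n$ and let $n\to\infty$ to get \eqref{taillow}. The last assertion follows because
$H(R)\to\infty$ as $R\to\infty$.
\end{proof}

\begin{corollary}\label{criterion}
Let $\omega$ be a cost. The infimum of $\E\omega(D)$, taken over invariant matchings or over
semi-discrete invariant plans, is comparable with $\int_0^\infty\omega'(r)\tau(r)\,dr$. For $d=2$ it
is finite if and only if \eqref{test} holds. For $d=1$ it is finite if and only if
$\int_1^\infty\omega(r)r^{-3/2}dr<\infty$.
\end{corollary}
\begin{proof}
The upper bound follows from \eqref{tailup}. The left-hand side of \eqref{taillow} equals
$\E\omega_R(D)$, so Lemma~\ref{mixture} gives $\E\omega(D)\ge c\int_0^L\omega'\tau$ for every $L>0$.
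Finally, $\int_0^\infty\omega'\tau=\int_0^\infty\omega|\tau'|$ by Tonelli's theorem, and
$|\tau'(r)|\approx\tau(r)/r$ for $r\ge1$.
\end{proof}

We return to the unit cube. Since $\tau\ge c$ on $[0,1]$, Theorem~\ref{main} always gives
$E_n(\omega)\ge c\,\omega(n^{-1/d})$. We now describe the costs for which this nearest-neighbour bound
is sharp. Condition (i) below says that the upper Matuszewska index \cite[Section~2.1]{BGT} of $\omega$
at zero is less than $d/2$.

\begin{theorem}\label{local}
For $d\in\{1,2\}$ and a nonzero cost $\omega$, the following are equivalent:
\begin{description}
\item[\it (i)] There are $0\le\alpha<d/2$ and $A<\infty$ such that
$\omega(\lambda\delta)\le A\lambda^\alpha\omega(\delta)$ whenever $0<\delta\le1$ and
$1\le\lambda\le1/\delta$.
\item[\it (ii)] $\sup_nE_n(\omega)/\omega(n^{-1/d})<\infty$.
\end{description}
\end{theorem}
\begin{proof}
We have $\tau(t)\le(1+t)^{-d/2}$ and $|\tau'(t)|\le C(1+t)^{-1-d/2}$. So (i) and the second formula in
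\eqref{J} show that $J(\delta)/\omega(\delta)$ is bounded. By Theorem~\ref{main} this gives (ii).

Assume (ii). For $0<\delta\le1$ and $n=\lfloor\delta^{-d}\rfloor$ we have
$\delta\le n^{-1/d}\le2\delta$. Since $J$ is nondecreasing and $\omega(2\delta)\le2\omega(\delta)$,
Theorem~\ref{main} yields $A_1<\infty$ such that
\begin{equation}\label{JA}
J(\delta)\le A_1\omega(\delta),\qquad0<\delta\le1.
\end{equation}
Let $1\le\lambda\le1/\delta$. Both $\omega'$ and $\tau$ are nonincreasing, so by Chebyshev's integral
inequality,
\begin{equation}\label{cheb}
A_1\omega(\delta)\ge\int_0^{\lambda\delta}\omega'(r)\tau(r/\delta)\,dr
\ge\omega(\lambda\delta)H(\lambda)/\lambda .
\end{equation}
We claim that
\begin{equation}\label{gain}
\omega(\lambda\delta)\le\varepsilon(\lambda)\lambda^{d/2}\omega(\delta),
\end{equation}
where $\varepsilon$ does not depend on $\delta$ and $\varepsilon(\lambda)\to0$ as $\lambda\to\infty$.
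For $d=2$ this is \eqref{cheb}. For $d=1$, \eqref{cheb} gives
$\omega(\lambda\delta)\le A_2\sqrt\lambda\,\omega(\delta)$ with a constant $A_2$. For
$1\le t\le\lambda$ we apply this bound to $t\delta$ and $\lambda/t$ in place of $\delta$ and $\lambda$.
By \eqref{JA} and \eqref{J},
$$
A_1\omega(\delta)\ge\int_1^\lambda\omega(\delta t)|\tau'(t)|\,dt
\ge\frac{c\,\omega(\lambda\delta)}{A_2\sqrt\lambda}\,\log\lambda ,
$$
and the claim follows.

Fix $\lambda_0\ge4$ with $\varepsilon(\lambda_0)\le1/2$, and let $\alpha=d/2-\log2/\log\lambda_0$.
Iterating \eqref{gain}, we get $\omega(\lambda_0^j\delta)\le\lambda_0^{j\alpha}\omega(\delta)$ as long as
$\lambda_0^j\delta\le1$. By concavity, (i) holds with $A=\lambda_0$.
\end{proof}

We end with the critical exponent on the line, where the order given by Theorem~\ref{main} can be
sharpened to a limit.

\begin{theorem}\label{critical}
Let $U_1,U_1',U_2,U_2',\dots$ be independent and uniform in $[0,1)$, and let
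$M_n=\min_\sigma\sum_{i=1}^n|U_i-U'_{\sigma(i)}|^{1/2}$. There is $\kappa\in(0,\infty)$ such that
$$
\lim_{n\to\infty}\frac{M_n}{\sqrt n\,\log n}=\kappa\qquad\text{almost surely and in }L^2.
$$
\end{theorem}
\begin{proof}
Moving one point changes $M_n$ by at most $1$. So by McDiarmid's inequality,
$\p(|M_n-\E M_n|>t)\le2e^{-t^2/n}$. By Theorem~\ref{main}, $\E M_n\approx\sqrt n\log n$ for $n\ge2$. It
therefore suffices to prove that $\E M_n/(\sqrt n\log n)$ converges.

For a finite signed measure $\eta$ on $[0,1)$ we define the seminorm
$$
\|\eta\|=\sup\Big\{\int f\,d\eta:\ |f(x)-f(y)|\le|x-y|^{1/2},\ \int_0^1f(x)\,dx=0\Big\}.
$$
It does not exceed the total variation of $\eta$. By Kantorovich--Rubinstein duality \cite{Villani},
$M_n=\|\sum_{i\le n}(\delta_{U_i}-\delta_{U_i'})\|$.

Let $\eta_k$ be obtained from $\eta$ by spreading its mass uniformly over each dyadic interval of length
$2^{-k}$, and let $\eta_\infty=\eta$. Note that $\|\eta_0\|=0$. Let $I^-,I^+$ be the halves of a dyadic
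interval $I$, and let $f_I$ be the mean of $f$ over $I$. Then
$$
\int f\,d(\eta_{j+1}-\eta_j)=\frac12\sum_{|I|=2^{-j}}(f_{I^-}-f_{I^+})\big(\eta(I^-)-\eta(I^+)\big).
$$
Hence, for $0\le k<l\le\infty$,
\begin{equation}\label{haar}
\|\eta_l-\eta_k\|\le\sum_{k\le j<l}2^{-j/2}\sum_{|I|=2^{-j}}|\eta(I^-)-\eta(I^+)|.
\end{equation}
For $z\in\R^{2^k}$, let $[z]$ be the signed measure which spreads $z_i$ uniformly over the $i$-th dyadic
interval of length $2^{-k}$. If the $z_i$ are independent and centered, with variance $s^2$, then
\eqref{haar} gives
\begin{equation}\label{noise}
\E\|[z]\|\le\sum_{j<k}2^{-j/2}\,2^j\,s\,2^{(k-j)/2}=k\,2^{k/2}s .
\end{equation}

Let $a_k=\E\|[2^{-k/2}Z]\|$, where $Z$ is a standard Gaussian vector in $\R^{2^k}$. We claim that
$$
a_{k+l}\le a_k+a_l .
$$
Indeed, let $\eta=[2^{-(k+l)/2}Z]$ with $Z\in\R^{2^{k+l}}$. Then $\E\|\eta_k\|=a_k$, and
$$
\int f\,d(\eta-\eta_k)=\sum_{|I|=2^{-k}}\int_I(f-f_I)\,d\eta .
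$$
We rescale $I$ to $[0,1)$. If $f$ is admissible in the definition of $\|\cdot\|$, then so is the rescaled
$2^{k/2}(f-f_I)$. The restriction of $\eta$ to $I$ becomes a copy of $2^{-k/2}[2^{-l/2}Z']$, with $Z'$
standard Gaussian in $\R^{2^l}$. Thus each of the $2^k$ terms has expected supremum at most $2^{-k}a_l$,
which proves the claim. By Fekete's lemma, $a_k/k$ converges to some $a\in[0,\infty)$.

Now let $\eta=\sum_{i\le N}\delta_{U_i}-\sum_{i\le N'}\delta_{U_i'}$, where $N,N'$ are Poisson variables
with mean $n$, independent of each other and of the points. Then
\begin{equation}\label{depo}
\big|\E M_n-\E\|\eta\|\big|\le2\,\E|N-n|\le2\sqrt n .
\end{equation}
For large $n$ we choose $k$ so that $\lambda=n2^{-k}$ lies in $[\log n,2\log n)$. If $|I|=2^{-j}$, then
$\E|\eta(I^-)-\eta(I^+)|\le(2n2^{-j})^{1/2}\wedge(2n2^{-j})$. By \eqref{haar},
\begin{equation}\label{small}
\E\|\eta-\eta_k\|\le\sum_{j\ge k}\sqrt{2n}\wedge\big(2n2^{-j/2}\big)\le C\sqrt n\,(1+\log\lambda).
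\end{equation}

We have $\eta_k=[\xi]$, where the $\xi_i$ are independent, and each is the difference of two independent
Poisson variables with mean $\lambda$. The variable $\xi_1/\sqrt{2\lambda}$ has second moment $1$ and
converges in law to the standard normal distribution as $\lambda\to\infty$. It therefore converges in the
quadratic Wasserstein distance \cite[Theorem~6.9]{Villani}. So we can construct independent identically
distributed pairs $(\xi_i,Z_i)$, with $Z_i$ standard normal, such that
$\E(\xi_i-\sqrt{2\lambda}\,Z_i)^2=o(\lambda)$. Applying \eqref{noise} to $z=\xi-\sqrt{2\lambda}\,Z$, we get
$$
\E\|\eta_k\|=\sqrt{2n}\,a_k+o(k\sqrt n).
$$
Since $k/\log n\to1/\log2$, this, \eqref{depo} and \eqref{small} show that $\E M_n/(\sqrt n\log n)$
converges to $\kappa=a\sqrt2/\log2$.
\end{proof}

\end{document}
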